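# The sharp Sobolev threshold for the 3D compressible Euler equations with rough vorticity and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the three-dimensional compressible Euler equations with density and velocity in $H^s$, and with vorticity and entropy gradient in $H^\sigma$, where $3/2<\sigma\le2$. We prove local well-posedness for $s>\frac32+\frac{2}{2+\sigma}$. For $2\le s<\frac32+\frac2{2+\sigma}$ we construct arbitrarily small isentropic data that have no local solution in $H^s$. In particular, Q. Wang's conjecture of well-posedness for all $s>2$, $\sigma>3/2$ is false.

## 1. Introduction

Let $v$ be the velocity, $\rho$ the logarithmic density and $h$ the entropy of a gas in $\mathbb R^3$ with pressure law $p=\varrho^\gamma e^h$, $\gamma>1$. Put $\beta=\gamma-1$ and $\mathbf T=\partial_t+v\cdot\nabla$. With the background sound speed normalized to $1$, the equations are
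$$\mathbf T\rho=-\operatorname{div}v,\qquad \mathbf Tv=-e^{\beta\rho+h}\nabla(\rho+h/\gamma),\qquad \mathbf Th=0. \tag{1.1}$$
For $3/2<\sigma\le s\le\sigma+1$ define
$$\|(\rho,v,h)\|_{X^{s,\sigma}}=\|(\rho,v)\|_{H^s}+\|\operatorname{curl}v\|_{H^\sigma}+\|h\|_{H^{\sigma+1}}.$$
Since $H^s\cdot H^\sigma\subset H^\sigma$, one may equally use the specific vorticity $e^{-\rho}\operatorname{curl}v$.

### Previous results

The classical theory requires $s>5/2$ [12]. For irrotational isentropic flow, Smith and Tataru [15] proved well-posedness for $s>2$, and this fails at $s=2$ [11, 2]. Disconzi, Luo, Mazzone and Speck [8] treated $s,\sigma>2$ under an additional Hölder hypothesis. Wang [18] treated isentropic flow with $2<\sigma<s$ without that hypothesis.

The best results I know of for (1.1) are those of Andersson and Zhang [3]. They prove well-posedness in three cases:

- $2<\sigma<s\le 5/2$;
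- $\sigma=2<s$, for isentropic flow (their main theorem);
- $s=5/2$, with $\sigma$ slightly above $3/2$.

Later work of Zhang treats the relativistic and two-dimensional systems [20, 21]. For incompressible flow, $\sigma>3/2$ is necessary [6]. Wang [18] conjectured well-posedness for all $s>2$, $\sigma>3/2$, and in particular on the line $\sigma=s-\frac12$. The same expectation, with entropy, is stated in [3].

### New results

Set
$$s_*(\sigma)=\frac32+\frac2{2+\sigma}=2+\frac{2-\sigma}{2(2+\sigma)}.$$

**Theorem A.** *Let $3/2<\sigma\le2$ and $s_*(\sigma)<s\le\sigma+1$. For every $M$ there are $T,M_1>0$ such that each datum of $X^{s,\sigma}$ norm at most $M$ has a solution $(\rho,v,h)\in C([0,T];X^{s,\sigma})$ of (1.1) with*
$$\|(\rho,v,h)\|_{L^\infty X^{s,\sigma}}+\|\nabla_{t,x}(\rho,v,h)\|_{L^2L^\infty}\le M_1. \tag{1.2}$$
*It is unique among solutions in $C([0,T];H^s)$ with gradient in $L^1L^\infty$. It depends continuously on the datum, from $X^{s,\sigma}$ to $C([0,T];X^{s,\sigma})$.*

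**Theorem B.** *Let $3/2<\sigma<2$ and $2\le s<s_*(\sigma)$. There are data $(\rho_0,v_0,0)$ of arbitrarily small $X^{s,\sigma}$ norm for which the isentropic system has no solution $(\rho,v)\in L^\infty([0,T];H^s)$ for any $T>0$.*

Three consequences follow.

1. For every $s>2$, the vorticity and the entropy gradient may lie strictly below $H^2$. For $2<s\le5/2$, every $\sigma\le2$ with $\sigma>\max\{\frac32,\frac{10-4s}{2s-3}\}$ is allowed.
2. For $\sigma$ arbitrarily close to $3/2$, the exponent $5/2$ of [3] drops to $29/14$. No smaller exponent works for all such $\sigma$.
3. On Wang's line $\sigma=s-\frac12$, the threshold is $s=\sqrt{17}/2$ rather than $2$.

The borderline case $s=s_*(\sigma)$ is not treated here.

Besides the classical theory, the proof of Theorem A uses one known result.

**Theorem 0** ([18, Theorem 1.1] for $h=0$; [3, Theorem 1.1] in general). *Let $0<\delta<1/2$ and $Y=X^{2+\delta,\,2+\delta^2/30}$. For each $M$ there are $T,M_1>0$ such that data of $Y$ norm at most $M$ have a solution on $[0,T]$ satisfying (1.2) with $Y$ in place of $X^{s,\sigma}$.*

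For $H^\infty$ data this is the classical smooth solution, by uniqueness and the continuation criterion in [12]. The isentropic case of Theorem A uses only Wang's theorem. Theorem B does not use Theorem 0.

### Method

For Theorem A we compare the solution, on small space-time cells, with solutions given by Theorem 0. Summing Strichartz estimates over short intervals goes back to Bahouri–Chemin and Tataru [5, 17], and is used in [1, 3]. The exact exponent comes from the transversality of sound rays and particle paths. This gives a bilinear estimate, and it lets us choose the cell sizes by a stopping time in Lagrangian coordinates.

For Theorem B, a thin jet acts as a waveguide for sound, as in the linear counterexamples of Smith–Sogge and Smith–Tataru [13, 14]. We modulate the jet along its axis so that nonlinear steepening accumulates instead of averaging out. This resembles quasi-phase-matching in optics [4].

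## 2. Linear estimates

Define $q$ and $b$ by $1+\beta q=e^{\beta(\rho+h/\gamma)}$ and $1+b=e^{h/\gamma}$, and put $U=(q,v,b)$. Then (1.1) becomes $\mathcal L_UU=0$, where for $u=(u^q,u^v,u^b)$
$$\mathcal L_Uu=\big(\mathbf Tu^q+(1+\beta q)\operatorname{div}u^v,\ \ \mathbf Tu^v+(1+b)\nabla u^q,\ \ \mathbf Tu^b\big).$$
By the Moser estimates it suffices to work with $U\in X^{s,\sigma}$. The operator is affine in $U$, so $\mathcal L_Uu-\mathcal L_{U'}u=B(U-U',\nabla u)$ for a fixed bilinear map $B$.

Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\mathbb P=I-\mathbb Q$. Set
$$\Pi_+u=(u^q,\mathbb Qu^v,0),\qquad \Pi_-u=(0,\mathbb Pu^v,u^b).$$
These projections commute with $\mathcal L_U$ whenever $U$ is constant.

Let $P_{\le\mu}$ be a smooth radial Fourier cutoff, equal to $1$ for $|\xi|\le\mu$ and to $0$ for $|\xi|\ge2\mu$. Put $P_1=P_{\le1}$ and $P_\mu=P_{\le\mu}-P_{\le\mu/2}$ for $\mu=2,4,\dots$. Let $\tilde P_\mu$ be a slightly wider cutoff with $\tilde P_\mu P_\mu=P_\mu$. A function is *at frequency $\lambda$* if its spectrum lies in $\lambda/4\le|\xi|\le4\lambda$. It is *acoustic* if $u=\Pi_+u$. We write $B_R$ for the ball of radius $R$ about $0$.

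A *background* is an $H^\infty$ solution $U$ on a time interval of length at most $1$ with
$$\|U\|_{L^\infty L^\infty}+\|\nabla U\|_{L^1L^\infty}\le c_0.$$
Here $c_0=c_0(\gamma)$ is small. In particular, the flow $\Phi_t$ of $v$ is $2$-bi-Lipschitz, and all propagation speeds are at most $2$. Define
$$\|u\|_{W(U)}=\|u\|_{L^\infty L^2}+\|\mathcal L_Uu\|_{L^1L^2}.$$

The density $e=|u^q|^2/(1+\beta q)+|u^v|^2/(1+b)+|u^b|^2$ satisfies
$$\partial_te+\operatorname{div}\big(ev+2\operatorname{Re}(\overline{u^q}u^v)\big)=O(|u||\mathcal L_Uu|+|\nabla U||u|^2).$$
This gives finite propagation speed and, for any time $t_0$,
$$\|u\|_{W(U)}\lesssim\|u(t_0)\|_2+\|\mathcal L_Uu\|_{L^1L^2}. \tag{2.1}$$
Two solutions satisfy $\mathcal L_U(U'-U)=-B(U'-U,\nabla U')$. The same identity therefore gives $L^2$ Lipschitz dependence and uniqueness, also in cones, for all solutions in the uniqueness class of Theorem A.

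For $m\in C_c^\infty$, integration by parts in the kernel gives
$$\|[a,m(D/\lambda)]\nabla f\|_2\lesssim\|\nabla a\|_\infty\|f\|_2. \tag{2.2}$$
If $m$ vanishes for $|\xi|<1/2$, splitting $a$ and $f$ at frequency $\lambda/16$ improves this to
$$\|[a,m(D/\lambda)]\nabla f\|_2\lesssim\|\nabla a\|_\infty\|P_{>\lambda/16}f\|_2+\|\nabla f\|_\infty\|P_{>\lambda/16}a\|_2. \tag{2.3}$$

Let $\mathcal M$ be $m(D/\lambda)$ or $m(D/\lambda)\Pi_\pm$, with scalar $m\in C_c^\infty(\mathbb R^3\setminus0)$. Since $\mathcal M$ commutes with the constant coefficient operators, (2.2) gives
$$\|[\mathcal L_U,\mathcal M]u\|_2\lesssim\|\nabla U\|_\infty\|u\|_2,\qquad\|\mathcal Mu\|_{W(U)}\lesssim\|u\|_{W(U)}. \tag{2.4}$$

If $f=\Pi_-f$, then $\mathcal L_Uf=\mathbf Tf$. Integrating along particle paths gives
$$\|f^*\|_2\lesssim\|f\|_{W(U)},\qquad f^*(\alpha):=\sup_t|f(t,\Phi_t\alpha)|. \tag{2.5}$$

**Lemma 2.1 (local energy).** *Let $U$ be a background, $u$ acoustic at frequency $\lambda$, and $y(t)$ a curve with $|\dot y|\le c_0$. For all $R>0$,*
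$$\iint_{|x-y(t)|\le R}|u|^2\,dx\,dt\lesssim R\,\|u\|_{W(U)}^2.$$

*Proof.* Write $\xi=(\xi_1,\xi')$ and $u^v=(u_1,u')$. By (2.4), a finite partition of unity and a rotation, we may assume that $\xi_1\sim\lambda$ and $|\xi'|\le\epsilon\lambda$ on the spectrum of $u$. Here $\epsilon$ is a small absolute constant. Define the translation-invariant norm
$$[f]^2=\sup_{a\in\mathbb R}\iint_{|x_1-y_1(t)-a|\le R}|f|^2\,dx\,dt.$$
Since $u^v$ is curl free, $\widehat{u'}=(\xi'/\xi_1)\widehat{u_1}$. After a cutoff to the above region, this multiplier has a kernel of $L^1$ norm $O(\epsilon)$. Hence $[u']\lesssim\epsilon[u_1]$.

Using $\operatorname{curl}u^v=0$ again, the momentum $m=\operatorname{Re}(\overline{u^q}u_1)$ satisfies
$$\partial_tm+\operatorname{div}J=O(|u||\mathcal L_Uu|+|\nabla U||u|^2),$$
where
$$J_1=v_1m+\tfrac12(1+b)|u^q|^2+\tfrac12(1+\beta q)(|u_1|^2-|u'|^2).$$
Multiply by $\psi(x_1-y_1(t)-a)$, where $\psi'=1_{[-R,R]}$ and $|\psi|\le R$, and integrate. As $c_0$ is small, the term $(v_1-\dot y_1)m$ is absorbed, and
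$$[u^q]^2+[u_1]^2\lesssim[u']^2+R\|u\|_{W(U)}^2.$$
For small $\epsilon$, the term $[u']^2$ is absorbed as well. ∎

## 3. The energy estimate

In Sections 3–5, $s$ and $\sigma$ are as in Theorem A and $X=X^{s,\sigma}$. Fix $0<\delta<1/100$ with $4\delta<s-s_*(\sigma)$. We study $H^\infty$ solutions on $[0,T]$, $T\le1$, such that
$$\|U\|_{L^\infty X}+\|\nabla U\|_{L^2L^\infty}\le\eta. \tag{3.1}$$
The constant $\eta$ is small, and implicit constants do not depend on it.

Put $e_\mu(t)=\mu^s\|P_\mu U(t)\|_2+\mu^{\sigma+1}\|P_\mu\Pi_-U(t)\|_2$, so that $\|e(t)\|_{\ell^2}\approx\|U(t)\|_X$. The next lemma is a frequency envelope estimate in the sense of Tao [16]. Its normal form plays the role of the space-time integration by parts in [18].

**Lemma 3.1.** *There is a fixed bounded operator $\mathbf K$ on $\ell^2$ such that, under (3.1), the sequence $c=\mathbf Ke(0)$ satisfies*
$$\sup_te_\mu(t)+\mu^s\|P_\mu U\|_{W(U)}\lesssim c_\mu.$$
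*For $\mu\ge16$ we have $P_\mu\Pi_-U=z_\mu+N_\mu$, where both terms are at frequency $\mu$ and in the range of $\Pi_-$, and*
$$\mu^{\sigma+1}\|z_\mu\|_{W(U)}+\mu^{s+1}\|N_\mu\|_{L^\infty L^2}\lesssim c_\mu.$$
*If $b=0$, the last components of $z_\mu$ and $N_\mu$ vanish.*

*Proof.* Let $d_\mu=\sum_{\nu\ge\mu/256}\|P_\nu U\|_2$, and define $d_\mu^-$ in the same way with $\Pi_-U$. By (2.2) and (2.3),
$$\|\mathcal L_UP_\mu U\|_2\lesssim\|\nabla U\|_\infty d_\mu. \tag{3.2}$$

Let $\mu\ge16$. Write $f_{lo}=P_{\le\mu/16}f$, $f_{hi}=f-f_{lo}$ and $\omega=\operatorname{curl}v$. The equations for $\Pi_-U$ are
$$\partial_t\mathbb Pv+\mathbb P(\omega\times v+b\nabla q)=0,\qquad\partial_tb+v\cdot\nabla b=0.$$
Apply $P_\mu$, and split the factors $v$ and $q$ into low and high parts. Write $\equiv$ for equality up to $O_{L^2}(\|\nabla U\|_\infty d_\mu^-)$.

The operator $P_\mu$ annihilates products of two low parts, and $\|v_{hi}\|_\infty\lesssim\mu^{-1}\|\nabla v\|_\infty$. With $y=\mathbb Pv_{hi}$ we also have
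$$\operatorname{curl}y\times v_{lo}=v_{lo}\cdot\nabla y-\nabla(v_{lo}\cdot y)+\sum_jy^j\nabla v_{lo}^j.$$
Hence (2.2) gives
$$P_\mu\mathbb P(\omega\times v_{lo})\equiv v\cdot\nabla P_\mu\mathbb Pv,\qquad P_\mu(v_{lo}\cdot\nabla b)\equiv v\cdot\nabla P_\mu b.$$
The three terms $\omega\times\mathbb Pv_{hi}$, $\mathbb Pv_{hi}\cdot\nabla b$ and $P_\mu(b\nabla q_{lo})=P_\mu(b_{hi}\nabla q_{lo})$ are $\equiv0$. Finally, $\mathbb P(b\nabla q_{hi})=-\mathbb P(q_{hi}\nabla b)$. With $\Omega=(\omega,\nabla b)$ we obtain
$$\mathbf TP_\mu\Pi_-U\equiv P_\mu\Pi_-\Gamma(\Omega,\Pi_+U_{hi}),\qquad\Gamma(\Omega,u)=(0,\ u^q\nabla b-\omega\times u^v,\ -u^v\cdot\nabla b).$$

The right side is nearly a material derivative. Put
$$Z=-\Big(\frac{\Delta^{-1}\operatorname{div}v_{hi}}{1+b},\ \frac{\nabla\Delta^{-1}q_{hi}}{1+\beta q},\ 0\Big).$$
Apply $\Delta^{-1}\operatorname{div}P_\nu$ to the $v$ equation and $\nabla\Delta^{-1}P_\nu$ to the $q$ equation. Use (2.3), sum over $\nu>\mu/16$, and note that $|\mathbf TU|\lesssim|\nabla U|$. This gives
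$$\|Z\|_2\lesssim\mu^{-1}d_\mu,\qquad\|\mathbf TZ-\Pi_+U_{hi}\|_2\lesssim\|\nabla U\|_\infty\,\mu^{-1}d_\mu.$$
We have $\|\Omega\|_\infty\lesssim\eta$ because $\sigma>3/2$. Also $|\mathbf T\Omega|\lesssim|\Omega||\nabla U|$, because
$$\mathbf T\omega=\omega\cdot\nabla v-\omega\operatorname{div}v-\nabla b\times\nabla q,\qquad\mathbf T\partial_jb=-\partial_jv\cdot\nabla b.$$
Set $N_\mu=P_\mu\Pi_-\Gamma(\Omega,Z)$ and $z_\mu=P_\mu\Pi_-U-N_\mu$. One more use of (2.2) yields
$$\|N_\mu\|_2\lesssim\eta\mu^{-1}d_\mu,\qquad\|\mathbf Tz_\mu\|_2\lesssim\|\nabla U\|_\infty(d_\mu^-+\mu^{-1}d_\mu). \tag{3.3}$$

Let $\bar e_\mu=\sup_te_\mu(t)$ and $(Ke)_\mu=\sum_{\nu\ge\mu/256}(\mu/\nu)e_\nu$. The operator $K$ is positive and bounded on $\ell^2$, and $\mu^sd_\mu+\mu^{\sigma+1}d_\mu^-\lesssim(K\bar e)_\mu$. Since $\sigma\le s$, the estimates (2.1), (3.2) and (3.3) give
$$\bar e\le Ce(0)+C\eta K\bar e.$$
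Iterating, $\bar e\lesssim\sum_{n\ge0}(C\eta K)^ne(0)$. All the claims follow with $\mathbf K=K\sum_{n\ge0}(C\eta K)^n$. ∎

## 4. The Strichartz estimate

We first deduce a linear estimate from the nonlinear Theorem 0.

**Lemma 4.1.** *There are $\epsilon_1>0$ and $0<\tau_0\le1/2$ with the following property. Each $H^\infty$ datum with $\|\tilde U_0\|_Y\le\epsilon_1$ generates a background $\tilde U$ on $[0,\tau_0]$, and on every subinterval*
$$\|P_\nu\Pi_+u\|_{L^2L^\infty}\lesssim\nu^{1+\delta}\|u\|_{W(\tilde U)},\qquad\nu\ge2.$$

*Proof.* Theorem 0 gives $\|\nabla\tilde U\|_{L^1L^\infty}\lesssim\tau_0^{1/2}$, so $\tilde U$ is a background if $\epsilon_1$ and $\tau_0$ are small. Let $S(t,t_0)$ be the propagator of $\mathcal L_{\tilde U}$. Put
$$A=\sup_{t_0}\sup_{\|f\|_2\le1}\|P_\nu\Pi_+S(\cdot,t_0)f\|_{L^2([t_0,\tau_0];L^\infty)}.$$
This is finite by Bernstein's inequality. By Duhamel's formula it suffices to show $A\lesssim\nu^{1+\delta}$.

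Fix $t_0$ and a real $f\in H^\infty$ with $\|f\|_2\le1$. Let $\mathcal M=\tilde P_\nu\Pi_+$ and $a=\epsilon_1\nu^{-2-\delta}$. Since $\mathcal Mf$ is acoustic, $\|a\mathcal Mf\|_Y\lesssim\epsilon_1$. Apply Theorem 0 to the datum $\tilde U(t_0)+a\mathcal Mf$. For small $\tau_0$, independent of $\nu$, $f$ and $t_0$, we get a solution $U'$ on $[t_0,\tau_0]$ with
$$\|\nabla U'\|_{L^2L^\infty}\lesssim1,\qquad\|U'-\tilde U\|_{L^\infty L^2}\lesssim a.$$

Set $u=a^{-1}(U'-\tilde U)+(I-\mathcal M)S(\cdot,t_0)f$. Then $u(t_0)=f$. The difference equation and (2.4) give $\|\mathcal L_{\tilde U}u\|_{L^1L^2}\lesssim\tau_0^{1/2}$. Since $P_\nu\Pi_+(I-\mathcal M)=0$,
$$\|P_\nu\Pi_+u\|_{L^2L^\infty}\lesssim(a\nu)^{-1}\|\nabla(U'-\tilde U)\|_{L^2L^\infty}\lesssim\epsilon_1^{-1}\nu^{1+\delta}.$$
Duhamel's formula now gives $A\le C\epsilon_1^{-1}\nu^{1+\delta}+C\tau_0^{1/2}A$. Take $\tau_0$ small. ∎

Write $\|E\|_{W^1}=\|E\|_{W(\tilde U)}+\|\nabla E\|_{W(\tilde U)}$.

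**Lemma 4.2 (product estimate).** *Let $\tilde U$ be as in Lemma 4.1, and let $U$ be any background on $[0,T']\subset[0,\tau_0]$. If $u$ is acoustic at a dyadic frequency $\kappa\ge2$, then on $[0,T']$*
$$\big\||E|\,|u|\big\|_{L^2L^2}\lesssim\kappa^{2\delta}\|E\|_{W^1}\|u\|_{W(U)}.$$

*Proof.* Bernstein's inequality handles $P_1E$. It also handles $P_{>\kappa^2}E$, since $\|P_{>\kappa^2}E\|_2\|u\|_\infty\lesssim\kappa^{-1/2}\|\nabla E\|_2\|u\|_2$.

For $2\le\nu\le\kappa^2$, (2.4) gives $\|P_\nu\Pi_\pm E\|_{W(\tilde U)}\lesssim\nu^{-1}\|E\|_{W^1}$. By Lemma 4.1,
$$\|P_\nu\Pi_+E\|_{L^2L^\infty}\lesssim\nu^\delta\|E\|_{W^1}.$$
For $f=P_\nu\Pi_-E$, define $f^*$ using the flow $\tilde\Phi$ of $\tilde U$. From $f=\tilde P_\nu f$ and the Cauchy–Schwarz inequality,
$$|f(t,x)|^2\lesssim\nu^3\int\langle\nu(x-\tilde\Phi_t\alpha)\rangle^{-4}f^*(\alpha)^2\,d\alpha.$$
Apply Lemma 2.1 along each curve $\tilde\Phi_t\alpha$ with the radii $2^j/\nu$, $j\ge0$, and then use (2.5):
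$$\iint|f|^2|u|^2\lesssim\nu^2\|f^*\|_2^2\|u\|_{W(U)}^2\lesssim\|E\|_{W^1}^2\|u\|_{W(U)}^2.$$
Summing over $\nu\le\kappa^2$ finishes the proof. ∎

**Lemma 4.3 (one cell).** *Assume (3.1). Let $\ell\le1$ and $\lambda$ be dyadic, with $\Lambda=\lambda\ell\ge4$. Let $J=[t_0,t_1]\subset[0,T]$ have length at most $\tau_0\ell$. Suppose that*
$$U(t_0,x_0+\ell x)=\tilde U_0(x)+E_0(x)\ \text{ on }B_6,\qquad\|\tilde U_0\|_Y\le\epsilon_1,\quad\|E_0\|_{H^1}\le\Lambda^{-1}, \tag{4.1}$$
*with $\tilde U_0,E_0\in H^\infty$. Then every $g$ supported in $|x-x_0|\le4\ell$ satisfies, on $J$,*
$$\|P_\lambda\Pi_+g\|_{L^2L^\infty}\lesssim\lambda^{1+3\delta}\|g\|_{W(U)}.$$

*Proof.* Compose all functions with $(t,x)\mapsto(t_0+\ell t,x_0+\ell x)$, keeping their names. It suffices to prove the estimate in these variables with $\Lambda$ in place of $\lambda$, because $\ell^{1/2}\Lambda^{1+3\delta}\ell^{-3/2}\le\lambda^{1+3\delta}$.

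The rescaled $U$ is a background. By Lemma 3.1, the embedding $H^{1/2}\subset L^3$ and $\ell\le1$, it satisfies
$$\|\nabla^2P_1U\|_{L^\infty L^\infty}+\|\nabla^2P_{>1}\Pi_-U\|_{L^\infty L^3}\lesssim\eta,\qquad\|\nabla^2P_\kappa\Pi_+U\|_{W(U)}\lesssim\eta\kappa^{2-s}\quad(\kappa\ge2). \tag{4.2}$$

Let $\tilde U$ be the solution with datum $\tilde U_0$. Solve the linear problem
$$\mathcal L_{\tilde U}E=-B(E,\nabla U),\qquad E(0)=E_0.$$
The difference $U-\tilde U$ solves the same equation. By finite propagation speed, $E=U-\tilde U$ on $B_5$ throughout the time interval.

Differentiate the equation once, and use (2.1) and Gronwall's inequality. Then apply (4.2), $H^1\subset L^6$ and Lemma 4.2:
$$\|E\|_{W^1}\lesssim\|E_0\|_{H^1}+\big\||E||\nabla^2U|\big\|_{L^1L^2}\lesssim\Lambda^{-1}+\eta\Big(1+\sum_\kappa\kappa^{2+2\delta-s}\Big)\|E\|_{W^1}.$$
The sum converges, so $\|E\|_{W^1}\lesssim\Lambda^{-1}$ for small $\eta$.

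Let $u=P_\Lambda\Pi_+g$. Then $\|u\|_{W(U)}\lesssim\|g\|_{W(U)}$, and
$$\mathcal L_{\tilde U}u=\mathcal L_Uu-B(U-\tilde U,\nabla u).$$
On $B_5$, Lemma 4.2 bounds the last term in $L^1L^2$ by $C\Lambda^{2\delta}\Lambda^{-1}\Lambda\|g\|_{W(U)}$. Outside $B_5$ we use $|U-\tilde U|\lesssim1$ and the kernel bound $\|\nabla u\|_{L^2(|x|\ge5)}\lesssim\|g\|_2$. Thus $\|u\|_{W(\tilde U)}\lesssim\Lambda^{2\delta}\|g\|_{W(U)}$. Lemma 4.1, applied with $\nu\sim\Lambda$, concludes the proof. ∎

**Proposition 4.4.** *Under (3.1), for all $u$ and all dyadic $\lambda\ge2$,*
$$\|P_\lambda\Pi_+u\|_{L^2([0,T];L^\infty)}\lesssim\lambda^{s_*(\sigma)-1+4\delta}\|u\|_{W(U)}.$$

*Proof.* By Bernstein's inequality we may take $\lambda$ large. Replacing $u$ by $\tilde P_\lambda\Pi_+u$, we may assume that $u$ is acoustic at frequency $\lambda$. Let $\theta=\frac{2+\delta-\sigma}{2+\sigma}\in(0,\frac14)$, and choose a dyadic $\ell_0$ with $\ell_0\le\lambda^{-\theta}<2\ell_0$.

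*Step 1: a stopping time in the particle labels.* By Lemma 3.1, (2.4) and (2.5), the function
$$G=C^{-1}\eta^{-2}\sum_{\mu\ge16}\sum_{j=0}^4\mu^{2(\sigma+1-j)}\big((\nabla^jz_\mu)^*\big)^2$$
has $\int G\le1$ if $C$ is large. Call a dyadic cube $Q$ of side $\ell\le\ell_0$ *good* if
$$\int_{30Q}G\le\ell_0(\ell_0/\ell)^{1+\sigma},$$
and *bad* otherwise.

Every cube of side at most $\ell_0^2$ is good. So the maximal good cubes form a partition $\mathcal Q$ of $\mathbb R^3$, and their sides satisfy $\ell\ge\ell_0^2\ge\lambda^{-1/2}$.

There are $O(\ell_0^{-1}(\ell/\ell_0)^{1+\sigma})$ bad cubes of side $\ell$. Each cube of $\mathcal Q$ with side less than $\ell_0$ has a bad parent. Hence
$$\#\{Q\in\mathcal Q:\ell(Q)<\ell_0\}\lesssim\ell_0^{-1}. \tag{4.3}$$

*Step 2: good cubes satisfy (4.1) at all times.* Let $Q\in\mathcal Q$ have side $\ell$ and centre $\alpha_Q$. Fix $t_0$, and put $x_0=\Phi_{t_0}\alpha_Q$, $\Lambda=\lambda\ell$ and $f^\ell(x)=f(t_0,x_0+\ell x)$. Take $\chi\in C_c^\infty(B_7)$ equal to $1$ on $B_6$.

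We have $\Phi_{t_0}^{-1}(x_0+B_{7\ell})\subset30Q$, and
$$\ell^{2\sigma-1}\int_{30Q}G\le\ell_0^{2+\sigma}\ell^{\sigma-2}\le\Lambda^{-(2+\delta-\sigma)}.$$
By scaling and interpolation, for $\mu\ell\ge1$ and $0\le r\le4$,
$$\|\chi z_\mu^\ell\|_{H^r}\lesssim\eta\,\Lambda^{-(2+\delta-\sigma)/2}(\mu\ell)^{r-\sigma-1}. \tag{4.4}$$

Put $E_0=\chi\sum_{\mu\ell>\Lambda^{1/2}}z_\mu^\ell$ and $\tilde U_0=\chi U^\ell-E_0$. By (4.4) with $r=1$, we have $\|E_0\|_{H^1}\lesssim\eta\Lambda^{-1}$. Moreover,
$$\tilde U_0=\chi\Big(P_{\le1/\ell}U+P_{>1/\ell}\Pi_+U+\sum_{\mu\ell>1}N_\mu+\sum_{1<\mu\ell\le\Lambda^{1/2}}z_\mu\Big)^{\ell}.$$
After rescaling, the four terms are bounded as follows.

- All derivatives of the first are $O(\eta)$ pointwise.
- The second is acoustic and $O(\eta)$ in $H^s$.
- The third is $O(\eta)$ in $H^{s+1}$.
- The fourth, multiplied by $\chi$, is $O(\eta)$ in $H^{3+\delta}$ by (4.4).

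Multiplication by $\chi$ is bounded on $Y$, so $\|\tilde U_0\|_Y\lesssim\eta$. Thus (4.1) holds for small $\eta$. If $U$ is isentropic, so is $\tilde U_0$.

*Step 3: summation.* For each $Q\in\mathcal Q$, divide $[0,T]$ into $\lceil T/(\tau_0\ell)\rceil$ equal intervals $J=[t_0,t_1]$. With $x_0$ as in Step 2, set $g_{Q,J}=\chi_0((x-x_0)/\ell)u$, where $\chi_0\in C_c^\infty(B_4)$ equals $1$ on $B_3$.

For $t\in J$ we have $\Phi_t(Q)\subset x_0+B_{2\ell}$. On that ball,
$$|P_\lambda\Pi_+(u-g_{Q,J})|\lesssim\lambda^{3/2}(\lambda\ell)^{-3}\|u(t)\|_2\le\|u(t)\|_2.$$
The sets $\Phi_t(Q)$ cover $\mathbb R^3$. Therefore Lemma 4.3 gives
$$\|P_\lambda\Pi_+u\|_{L^2L^\infty}^2\lesssim\|u\|_{W(U)}^2+\lambda^{2+6\delta}\sum_Q\sum_J\|g_{Q,J}\|_{W(U),J}^2,$$
where the last norm is taken over $J$.

Let $\mathcal T_Q=\{(t,x):|x-\Phi_t\alpha_Q|\le5\ell\}$. Apply (2.1) to $g_{Q,J}$. If there is only one interval, use the initial time $0$. Otherwise $|J|\sim\ell$, and we average the initial time over $J$. In both cases $\sum_J\|g_{Q,J}\|_{W(U),J}^2\lesssim a_Q$, where
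$$a_Q=\|u(0)\|_{L^2(\alpha_Q+B_{5\ell})}^2+\ell^{-1}\|u\|_{L^2(\mathcal T_Q)}^2+\|1_{\mathcal T_Q}\mathcal L_Uu\|_{L^1L^2}^2.$$

The tubes with $\ell=\ell_0$ have bounded overlap. By Minkowski's inequality, their $a_Q$ sum to $O(\ell_0^{-1}\|u\|_{W(U)}^2)$. For each smaller cube, Lemma 2.1 gives $a_Q\lesssim\|u\|_{W(U)}^2$. By (4.3), these cubes contribute at most the same order.

The resulting constant is $\lambda^{1+3\delta+\theta/2}\le\lambda^{s_*(\sigma)-1+4\delta}$. ∎

## 5. Proof of Theorem A

**Small data.** Assume (3.1). By Sobolev embedding, $\nabla P_1U$ and $\nabla P_{>1}\Pi_-U$ are bounded pointwise by $C\|U\|_X$. Apply Proposition 4.4 to $\tilde P_\lambda U$ and use Lemma 3.1. This gives
$$\|U\|_{L^\infty X}+\|\nabla U\|_{L^2L^\infty}\lesssim\Big(1+\sum_\lambda\lambda^{s_*(\sigma)+4\delta-s}\Big)\|U_0\|_X\lesssim\|U_0\|_X. \tag{5.1}$$
If $\|U_0\|_X\le\epsilon_0\ll\eta$, this improves (3.1). By continuity in $T$ and the classical continuation criterion, such $H^\infty$ data have solutions on $[0,1]$ satisfying (5.1).

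Suppose that such data $U_0^n$ converge in $X$. The solutions are Cauchy in $C([0,1];L^2)$. The envelopes $\mathbf Ke^n(0)$ converge in $\ell^2$, so
$$\sup_n\|P_{>\mu}U^n\|_{L^\infty X}\to0\qquad\text{as }\mu\to\infty.$$
Hence $U^n$ converges in $C([0,1];X)$. The limit is a solution, and it inherits (5.1) and the envelope bound. The same argument, applied to these limits, gives continuous dependence for all small data in $X$.

**Large data.** Let $(q_*,v_*,b_*)$ be a constant state, and put $c_*^2=(1+\beta q_*)(1+b_*)$. The system is invariant under replacing $(1+\beta q,\,v,\,1+b)$ by
$$\Big(\frac{1+\beta q}{1+\beta q_*},\ \frac{v-v_*}{c_*},\ \frac{1+b}{1+b_*}\Big)\Big(\frac{rt}{c_*},\ y+rx+\frac{rt}{c_*}v_*\Big).$$
For each $y\in r\mathbb Z^3$, apply this transformation to $U_0$ with the constant state $U_0(y)$. Multiply the resulting $(q,v,b)$ by the cutoff $\chi$ of Step 2 above, and call the result $U_0^y$.

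Splitting into rescaled frequencies below and above $1$ gives $\|U_0^y\|_X\le C(M)r^{1/2}$. Fix $r=r(M)$ so that this is less than $\epsilon_0$. Solve with each datum $U_0^y$ and transform back. By finite propagation speed, for a time $T(M)$ the resulting solutions $V^y$ agree on the overlaps of the balls $y+B_{2r}$. They define a solution $U=\sum_y\psi_yV^y$ with datum $U_0$, where $\psi_y$ is a lattice partition of unity subordinate to these balls.

Since $\sigma\le s$, the usual localization of Sobolev norms gives $\|f\|_X^2\approx_r\sum_y\|\psi_yf\|_X^2$. It also shows that $U_0\mapsto(U_0(y),U_0^y)_y$ is continuous into $\ell^2(\mathbb R^5\times X)$, with bounds depending only on $M$. By (5.1),
$$\|\psi_yV^y\|_{L^\infty X}+\|\nabla V^y\|_{L^2L^\infty}\le C(M)\big(|U_0(y)|+\|U_0^y\|_X\big).$$
Square summation gives (1.2), the time derivatives being controlled by the equations.

Each $\psi_yV^y\in C([0,T];X)$ depends continuously on $U_0$. The $\ell^2$ tails are uniformly small along a convergent sequence of data. Thus $U\in C([0,T];X)$, and $U$ depends continuously on $U_0$. Uniqueness was shown in Section 2. ∎

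## 6. Proof of Theorem B

Here $s$ and $\sigma$ are as in Theorem B, and the auxiliary notation of Sections 3–5 is no longer in force. The system is
$$\mathbf Tq+(1+\beta q)\operatorname{div}v=0,\qquad\mathbf Tv+\nabla q=0. \tag{6.1}$$
A solution with $(\rho,v)\in L^\infty H^s$ has density bounded above and below. It is Lipschitz in time with values in $H^1$, and weakly continuous in $H^s$. So its $H^s$ bound holds at every time, and the chain rule applies to it.

In any dimension, $\chi$ denotes a smooth cutoff with $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

**Proposition 6.1.** *For every $M\ge1$ there is a datum $(\rho_0,v_0,0)\in C_c^\infty(B_3)$, of $X^{s,\sigma}$ norm at most $1/M$, with the following property. No solution on $[0,1/M]$ that agrees with it on $B_5$ at $t=0$ satisfies $\|(\rho,v)\|_{L^\infty H^s}\le M$.*

Theorem B follows. Take $M_j=2^j/\epsilon$ for $j\ge1$, translate the $j$-th datum by $20je_1$, and add. The sum has norm at most $\epsilon$. A solution in $L^\infty([0,T];H^s)$ would contradict the proposition for large $j$.

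### 6.1 A waveguide in which sound obeys Burgers' equation

Use variables $(y,z)\in\mathbb R^2\times\mathbb R$. Fix $g_0\in C_c^\infty(\mathbb R)$ with $\min g_0'=-1$, and solve
$$\partial_\tau g+g\,\partial_zg=0,\qquad g(0,y,z)=\chi(y)g_0(z).$$
The solution is smooth and compactly supported for $\tau<1$. For $|y|\le1$ it is independent of $y$, its $L^2_z$ norm is constant, and $\sup_z|\partial_zg|\ge(1-\tau)^{-1}$. Since $s>3/2$, one-dimensional Sobolev embedding gives
$$\||D_z|^sg(\tau)\|_{L^2(\mathbb R^3)}\to\infty\qquad\text{as }\tau\to1. \tag{6.2}$$

For $u=\partial_z\Psi$, define
$$\mathcal K=\partial_\zeta u+\tfrac12k(\zeta)|y|^2\partial_zu+\tfrac12\Delta_y\Psi+\varepsilon u\,\partial_zu.$$
The equation $\mathcal K=0$ is the Khokhlov–Zabolotskaya equation [19] with a quadratic potential.

**Lemma 6.2.** *Let $\tau_1,\eta\in(0,1)$. There are a smooth periodic function $k$ and a constant $C_\eta$ with the following property. For each $\varepsilon\in(0,1]$ there are $\zeta_1\le C_\eta/\varepsilon$ and a real function $\Psi$ on $[0,\zeta_1]\times\mathbb R^3$ such that:*

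*(a) Each $\partial_\zeta^j\Psi$ is bounded in the Schwartz space, uniformly in $\zeta$ and $\varepsilon$. The function $\Psi(0)$ does not depend on $\varepsilon$.*

*(b) $\|\mathcal K\|_{L^1L^2}\le4\eta$, and $\varepsilon\|\partial_zu\|_{L^1L^\infty}\le\sup_{\tau\le\tau_1}\|\partial_zg\|_\infty+4$.*

*(c) $\||D_z|^su(0)\|_2\le\||D_z|^sg(0)\|_2$. For every bounded function $m$,*
$$\|m(D_z)u(\zeta_1)\|_2\ge\|m(D_z)g(\tau_1)\|_2-\eta\|m\|_\infty.$$

*Proof.* *Step 1: the oscillator.* Let $g^\flat=m_0(D_z)g$, where $m_0\in C_c^\infty(\mathbb R\setminus0)$ is even and $0\le m_0\le1$. As $m_0$ increases to $1$, we have $g^\flat\to g$ in $C^1([0,\tau_1];H^3)$. Fix $m_0$ so that on $[0,\tau_1]$
$$\|g^\flat-g\|_2\le\eta,\qquad\|\partial_\tau g^\flat+g^\flat\partial_zg^\flat\|_2\le\eta,\qquad\|\partial_zg^\flat\|_\infty\le\|\partial_zg\|_\infty+1.$$

In variables $(Y,Z)\in\mathbb R^2\times\mathbb R$, let $S(\phi)$ be the propagator of
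$$\mathcal K_0=\partial_\phi+\tfrac12|Y|^2\partial_Z+\tfrac12\partial_Z^{-1}\Delta_Y.$$
At $Z$-frequency $\xi\ne0$ it equals $e^{-i\phi H_\xi}$, where $H_\xi=-\frac1{2\xi}\Delta_Y+\frac\xi2|Y|^2$. A dilation conjugates $H_\xi$ to $\operatorname{sgn}\xi$ times the standard two-dimensional harmonic oscillator, whose spectrum is $\{1,2,\dots\}$.

Thus $S$ is unitary, commutes with $D_Z$, preserves real functions, and satisfies $S(2\pi)=I$. Since $\xi$ stays in a compact subset of $\mathbb R\setminus0$, the function $S(\phi)g^\flat(\tau)$ is smooth in $(\phi,\tau)$ with values in the Schwartz space. So is its antiderivative $\partial_Z^{-1}S(\phi)g^\flat(\tau)$.

Put
$$F(\phi,\tau)=S\partial_\tau g^\flat+(Sg^\flat)\,\partial_Z(Sg^\flat).$$
By continuity and periodicity there is $\phi_0\in(0,\pi)$ such that
$$\|F\|_2\le2\eta,\qquad\|\partial_ZSg^\flat\|_\infty\le\|\partial_zg\|_\infty+2\qquad\text{if }\operatorname{dist}(\phi,2\pi\mathbb Z)\le\phi_0. \tag{6.3}$$
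For all $\phi$, both left sides are at most some constant $C^\flat$.

*Step 2: the modulation.* Choose a smooth, positive, $2\pi$-periodic function $R(\phi)$ with
$$\int_0^{2\pi}R\,d\phi=1,\qquad\int_{\phi_0}^{2\pi-\phi_0}R\,d\phi\le\eta/C^\flat.$$
Relate the three time variables, all starting at $0$, by
$$d\zeta=R^2\,d\phi,\qquad d\tau=\varepsilon R\,d\phi.$$
Let $\zeta_1$ correspond to $\tau_1$. Each period advances $\tau$ by $\varepsilon$, so at most $2/\varepsilon$ periods occur. Hence $\zeta_1\le C_\eta/\varepsilon$. Also, the set of $\tau\le\tau_1$ not covered by (6.3) has measure at most $2\eta/C^\flat$.

We now use the lens transform (see [9, 10]). With dots denoting $d/d\zeta$, set
$$k=R^{-4}-\ddot R/R,\qquad Y=y/R,\qquad Z=z+\frac{\dot R}{2R}|y|^2,$$
$$\tilde u=S(\phi)g^\flat(\tau),\qquad u=R^{-1}\tilde u(\phi,Y,Z),\qquad\Psi=\partial_z^{-1}u.$$
The function $k$ is periodic in $\zeta$ and independent of $\varepsilon$, and (a) holds. The map $\tilde u\mapsto u$ is unitary and intertwines $D_Z$ with $D_z$. This proves (c).

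With $\mathsf a=\dot R/R$, the chain rule gives
$$R\,\partial_\zeta u=R^{-2}\partial_\phi\tilde u-\mathsf a(1+Y\cdot\nabla_Y)\tilde u+\tfrac12\dot{\mathsf a}|y|^2\partial_Z\tilde u,$$
$$\tfrac12R\,\Delta_y\Psi=\tfrac12R^{-2}\partial_Z^{-1}\Delta_Y\tilde u+\mathsf a(1+Y\cdot\nabla_Y)\tilde u+\tfrac12\mathsf a^2|y|^2\partial_Z\tilde u.$$
Since $\dot{\mathsf a}+\mathsf a^2+k=R^{-4}$, it follows that
$$\mathcal K=R^{-3}(\mathcal K_0\tilde u+\varepsilon R\,\tilde u\,\partial_Z\tilde u)=\varepsilon R^{-2}F.$$
Changing variables,
$$\|\mathcal K\|_{L^1L^2}=\int_0^{\tau_1}\|F\|_2\,d\tau,\qquad\varepsilon\|\partial_zu\|_{L^1L^\infty}=\int_0^{\tau_1}\|\partial_ZSg^\flat\|_\infty\,d\tau.$$
Now (b) follows from (6.3) and the bound on the exceptional set. ∎

### 6.2 An approximate Euler solution

Fix $\theta$ with $2(s-2)<\theta<\frac{2-\sigma}{2+\sigma}$. This is possible exactly because $s<s_*(\sigma)$. Note that $0<\theta<1/7$.

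For now keep $a>0$, $\tau_1$ and $\eta$ fixed, and let $\lambda\to\infty$. Set
$$\kappa=\lambda^\theta,\qquad\alpha=\frac\kappa\lambda,\qquad r=(\lambda\kappa)^{-1/2},\qquad A=a\lambda^{1-s}\kappa^{1/2},\qquad\varepsilon=\frac{(\gamma+1)A}{2\alpha}.$$
Then $\varepsilon\to0$ and $A\lambda\to\infty$. Take $k$, $\Psi$ and $\zeta_1$ from Lemma 6.2. The time $t_1=\zeta_1/\kappa$ is $O(1/(A\lambda))$, so $t_1\to0$.

Write $x=(x',x_3)$, and put
$$\zeta=\kappa t,\qquad y=x'/r,\qquad z=\lambda(x_3-t).$$
For any profile $F(y,z)$,
$$\|AF\|_{L^2_x}=a\lambda^{-s}\|F\|_2,\qquad\|AF\|_{H^s_x}=a\big\|(\lambda^{-2}+\alpha|D_y|^2+D_z^2)^{s/2}F\big\|_2. \tag{6.4}$$

**The jet.** Let $r_1=\lambda^\iota r$, with $\iota>0$ small. Define a stationary divergence-free field
$$V=(-\partial_3\mathbf G,\ \operatorname{div}_{x'}\mathbf G),\qquad\mathbf G=\tfrac18\kappa^2k(\kappa x_3)|x'|^2x'\,\chi(x'/r_1)\chi(x_3).$$
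Where the cutoffs equal $1$, we have $V_3=\frac12\kappa^2k(\kappa x_3)|x'|^2$.

The support of $V$ has volume $O(r_1^2)$. We have $|V_3|\lesssim(\kappa r_1)^2$ and $|V'|\lesssim(\kappa r_1)^3$. An $x'$ derivative costs $r_1^{-1}$, and an $x_3$ derivative costs $\kappa\le r_1^{-1}$. Therefore, if $\iota$ is small enough,
$$\|V\|_{H^{\sigma+1}}\lesssim\kappa^2r_1^{2-\sigma}=o(1),\qquad\|V\cdot\nabla V\|_2\lesssim(\kappa r_1)^5=o(\lambda^{-s}). \tag{6.5}$$
The first bound uses $\kappa^2r^{2-\sigma}=\lambda^{((2+\sigma)\theta-(2-\sigma))/2}$. The second uses $(\kappa r)^5=\lambda^{-5(1-\theta)/2}$ and $\frac52(1-\theta)>2+\frac\theta2>s$. The first bound also gives $\|\nabla V\|_\infty=o(1)$.

**The sound wave.** With $D_V=\partial_t+V\cdot\nabla$, put
$$f=\chi(x)A\lambda^{-1}\Psi(\zeta,y,z),\qquad\bar v=V+\nabla f,\qquad\bar q=-D_Vf-\tfrac12|\nabla f|^2.$$
These functions are supported in $B_3$. The residuals of $(\bar q,\bar v)$ in (6.1) are exactly
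$$\mathcal R^v=V\cdot\nabla V+\operatorname{curl}V\times\nabla f,$$
$$\mathcal R^q=(\Delta-D_V^2)f-\tfrac12D_V|\nabla f|^2+\nabla f\cdot\nabla\bar q+\beta\bar q\,\Delta f.$$
By (6.4) and (6.5), $\|\mathcal R^v\|_2=o(\lambda^{-s})$ uniformly on $[0,t_1]$.

We now expand $\mathcal R^q$. The cutoffs in $f$ and $V$ act only where $|y|+|z|\ge\lambda^\iota$. By Lemma 6.2(a), they contribute $O(\lambda^{-N})$ for every $N$. Ignoring them, and using $\kappa x_3=\zeta+\alpha z$ and $(\kappa r)^2=\alpha$, we have
$$\nabla=\lambda(\alpha^{1/2}\nabla_y,\partial_z),\qquad D_V=\lambda\Big[-\partial_z+\alpha\big(\partial_\zeta+\tfrac12k(\zeta)|y|^2\partial_z\big)+\alpha^2\mathcal D\Big].$$
Here $\mathcal D$ is a vector field in $(y,z)$. Its coefficients and their derivatives grow at most polynomially, uniformly in $\lambda$ and $\zeta$.

Since $A\lesssim\alpha$, we obtain, with remainders bounded in the Schwartz space,
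$$\bar q=A(u+O(\alpha)),\qquad(\Delta-D_V^2)f=2A\kappa\big(\partial_\zeta u+\tfrac12k|y|^2\partial_zu+\tfrac12\Delta_y\Psi+O(\alpha)\big).$$
The three nonlinear terms of $\mathcal R^q$ add up to $(2+\beta)\lambda A^2(u\,\partial_zu+O(\alpha))$. Since $(2+\beta)\lambda A^2=2A\kappa\varepsilon$,
$$\mathcal R^q=2A\kappa\big(\mathcal K+O(\alpha)\big).$$

Now $\kappa\,dt=d\zeta$ and $\kappa\alpha\to0$. So (6.4) and Lemma 6.2(b) give, for large $\lambda$,
$$\|(\mathcal R^q,\mathcal R^v)\|_{L^1([0,t_1];L^2)}\le9\eta a\lambda^{-s}. \tag{6.6}$$
Also $|\nabla^2f|\le A\lambda(|\partial_zu|+O(\alpha^{1/2}))$ and $A\lambda t_1=O(1)$. Thus, for large $\lambda$,
$$\|\nabla\bar v\|_{L^1([0,t_1];L^\infty)}\le\sup_{\tau\le\tau_1}\|\partial_zg\|_\infty+5. \tag{6.7}$$
The right side does not depend on $\eta$.

Take the datum $\rho_0=\beta^{-1}\log(1+\beta\bar q(0))$, $v_0=\bar v(0)$. Its vorticity is $\operatorname{curl}V$. By (6.4), (6.5) and Lemma 6.2(a),(c),
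$$\limsup_{\lambda\to\infty}\|(\rho_0,v_0,0)\|_{X^{s,\sigma}}\le C_0a, \tag{6.8}$$
where $C_0$ does not depend on $a$, $\tau_1$ or $\eta$.

### 6.3 Proof of Proposition 6.1

Suppose that a solution agrees with this datum on $B_5$ and satisfies $\|(\rho,v)\|_{L^\infty([0,1/M];H^s)}\le M$. For large $\lambda$ we have $t_1\le1/M$. We compare the solution with $(\bar q,\bar v)$ by the relative energy method of Dafermos and DiPerna (see [7]).

Let $n=(1+\beta q)^{1/\beta}=e^\rho$, and define $\bar n$ from $\bar q$ in the same way. Choose $H$ with $H'(n)=q$, and put $P=nH'-H$, so that $P'(n)=1+\beta q$. Write
$$H(n|\bar n)=H(n)-H(\bar n)-H'(\bar n)(n-\bar n),$$
and define $P(n|\bar n)$ likewise. With $d=v-\bar v$ and $\mathcal E=\frac12n|d|^2+H(n|\bar n)$, the equations give
$$\begin{aligned}\partial_t\mathcal E&+\operatorname{div}\Big(\tfrac12n|d|^2v+H(n|\bar n)\bar v+n(q-\bar q)d\Big)\\&=-n\,d\cdot(d\cdot\nabla)\bar v-P(n|\bar n)\operatorname{div}\bar v-n\,d\cdot\mathcal R^v-(n-\bar n)\mathcal R^q.\end{aligned}$$

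With constants depending only on $M$, we have $\mathcal E\approx|d|^2+|n-\bar n|^2$, and the flux is bounded by $C_M\mathcal E$. Also $\mathcal E(0)=0$ on $B_5$. Integrate over $|x|\le5-C_Mt$, and apply Gronwall's inequality with (6.6) and (6.7). For large $\lambda$,
$$\|(v-\bar v)(t_1)\|_{L^2(B_4)}\le C_1\eta a\lambda^{-s}, \tag{6.9}$$
where $C_1=C_1(M,\tau_1)$ does not depend on $\eta$.

Let $\chi_1\in C_c^\infty(B_4)$ equal $1$ on $B_3$, with $0\le\chi_1\le1$. Let $C_2$ be its norm as a multiplier on $H^s$. For $L>0$, put $m(\xi)=|\xi|^s1_{|\xi|\le L}$. We have $\chi_1\bar v_3=\bar v_3=V_3+Au+O_{L^2}(\lambda^{-N})$. Hence (6.4), (6.5), (6.9) and Lemma 6.2(c) give
$$\begin{aligned}C_2M&\ge\lambda^s\|m(D_3/\lambda)(\chi_1v_3)(t_1)\|_2\\&\ge a\|m(D_z)g(\tau_1)\|_2-(1+C_1)aL^s\eta-o(1).\end{aligned} \tag{6.10}$$

Choose the parameters in the following order.

1. Choose $a$ with $C_0a<1/M$.
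2. By (6.2), choose $\tau_1<1$ and then $L$ so that $a\|m(D_z)g(\tau_1)\|_2>C_2M+2$.
3. Choose $\eta$ with $(1+C_1)aL^s\eta<1$.
4. Take $\lambda$ large.

These choices depend on $M$ but not on the hypothetical solution. By (6.8), the datum has norm at most $1/M$, while (6.10) is impossible. This proves Proposition 6.1 and Theorem B. ∎
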